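# Weak amenability — buildings and their Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which groups acting properly and Weyl-transitively on a thick, locally finite building are weakly amenable. They are those whose Coxeter diagram has no irreducible affine subdiagram of rank at least 3. This decides the question for Kac–Moody groups over finite fields. For the same diagrams, and for all positive parameters, we prove that the Hecke von Neumann algebra has the weak\* completely bounded approximation property. Both results come from one expansion of the multiplier $z^{|w|}$, indexed by commuting families of finite parabolic subgroups.

## 0. Introduction

On a tree the kernel $z^{d(a,b)}$ is positive definite for $0<z<1$. Haagerup [Ha1] used this to approximate the constant function 1 on a free group by finitely supported multipliers of uniformly bounded norm. Locally compact groups admitting such approximations are called *weakly amenable*. For a simple algebraic group over a local field the rank decides the matter: weak amenability holds in rank one and fails in higher rank, see [CH], [Ha2], [LS], [Li].

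One way to go further is to replace the tree by another space. This has been done for Coxeter groups [Ja], [Fe], for finite-dimensional CAT(0) cube complexes [GH], [Mi], and for hyperbolic graphs of bounded degree [Oz]. These results cover right-angled buildings and hyperbolic buildings. They do not reach a Kazhdan group acting on an irreducible building that contains flats, and many Kac–Moody groups are of this kind.

Another way is to deform the group algebra of a Coxeter group $W$ into a Hecke algebra, and to ask whether its von Neumann algebra ${\cal N}_q(W)$ has the weak\* completely bounded approximation property (W\*CBAP). Caspers [Ca] proved this for right-angled $W$. Borst, Caspers and Wasilewski [BCW] pose the general problem, and record it as open unless $W$ is right-angled or $q=1$.

We treat the two questions together. Call a Coxeter system $(W,S)$ of finite rank **affine-free** if no $J\subseteq S$ with $\#J\ge3$ generates an irreducible affine Coxeter group.

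**Theorem 0.1.** *Let $X$ be a building of type $(W,S)$ whose panels have uniformly bounded size. Let a locally compact group $G$ act on $X$ by type-preserving automorphisms, with compact open chamber stabilizers.*

*a) If $W$ is affine-free, then $G$ is weakly amenable.*

*b) If $X$ is thick, the action is Weyl-transitive and $G$ is weakly amenable, then $W$ is affine-free.*

**Corollary 0.2.** *Let $\Lambda$ be a split Kac–Moody group over a finite field, and let $\overline\Lambda$ be its closure in the automorphism group of the positive building. Each of $\Lambda$ and $\overline\Lambda$ is weakly amenable if and only if the Weyl group is affine-free.*

The second theorem needs no building.

**Theorem 0.3.** *Let $W$ be affine-free, and let $q=(q_s)_{s\in S}$ be any system of positive parameters. Then ${\cal N}_q(W)$ has the W\*CBAP, and the reduced Hecke C\*-algebra has the CBAP.*

Right-angled groups and word hyperbolic Coxeter groups are affine-free. So is every Coxeter group with no label $m_{st}$ equal to 3 or 4. For example, take the path on $4k-1$ vertices with all labels 6. Its Coxeter group is irreducible and contains ${\bf Z}^k$, and over large fields the corresponding groups $\overline\Lambda$ have property (T) by [DJ]. By Corollary 0.2 they are weakly amenable.

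Theorem 0.3 does not settle the problem of [BCW] in full. The W\*CBAP remains open for irreducible non-affine groups that are not affine-free. We prove nothing about the Haagerup property, which is the other half of that problem.

Our method comes from Bader and Dymara [BD]. They expand a Hecke operator of a right-angled group over anti-chains of walls, with a factor $q-1$ for each wall. They then estimate the sum by counting the anti-chains met along a geodesic. We expand the multiplier $z^{|w|}$ in a similar way, with $1-z$ in the role of $q-1$. Outside the right-angled case, an anti-chain has to be replaced by a commuting family of finite irreducible parabolic subgroups. Each member of the family contributes a factor $1-z$. The geometric point is that it also contributes only one degree of freedom to the count.

Estimates in terms of $|1-z|/(1-|z|)$ go back to [PS] and [Oz]. Inclusion–exclusion over cubes was used for the same purpose in [GH] and [Mi], and free products of operator algebras were treated in [RX].

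There are three parts. Part I contains the geometry. Theorem 0.3 is proved in Part II. In Part III we carry the argument over to buildings and prove Theorem 0.1 and its corollary.

# I. Descents in a Coxeter group

## 1. Walls and cubes

Facts about Coxeter groups and buildings used without reference can be found in [AB] and [BB]. The letter $C$ stands for a constant that may change from line to line. It depends only on $(W,S)$ and, in later parts, on $q$ or on the size of the panels. "Bounded" means bounded by such a constant.

Elements of $W$ are called chambers, and walls are identified with reflections. We write $|w|$ for the length and put $d(a,b)=|a^{-1}b|$. If $a$ and $b$ are on the same side of a wall $t$, then
$$d(a,b)<d(a,tb).\tag{1.1}$$
The side of $t$ not containing $1$ is denoted $t^+$, and $N(w)=\{t\mid w\in t^+\}$. Thus $d(a,b)=\#(N(a)\triangle N(b))$.

We write $w=u\cdot v$ if $w=uv$ and $|w|=|u|+|v|$. Then $u$ is a *prefix* of $w$, in symbols $u\preceq w$. This is equivalent to $N(u)\subseteq N(w)$. The *support* of $w$ is the set of letters in a reduced word for $w$. For $J\subseteq S$, every $g$ factors as $g^J\cdot g_J$, with $g^J$ shortest in $gW_J$ and $g_J\in W_J$. If $W_J$ is finite, $w_J$ is its longest element.

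The descent set $D(u)=\{s\in S\mid |us|<|u|\}$ generates a finite group, and $u=(uw_I)\cdot w_I$ for every $I\subseteq D(u)$. The walls $usu^{-1}$, $s\in D(u)$, are the *descent walls* of $u$. We put
$$u^\circ=uw_{D(u)},\qquad r(u)=\hbox{the number of irreducible components of }D(u).$$

Walls are ordered by $t\le t'\iff t^+\supseteq t'^+$. An *ideal* is a finite set of walls that is closed under passing to smaller walls; each $N(w)$ is an ideal. Two walls *cross* if all four quadrants they determine are non-empty. Incomparable walls of $N(w)$ cross.

Let ${\cal X}$ be the 1-skeleton of the Niblo–Reeves cube complex. A vertex of ${\cal X}$ is a choice of one side of every wall, such that any two chosen sides meet and only finitely many of them miss $1$. The distance between two vertices is the number of walls on which they differ, that is, which *separate* them. Chambers are vertices. More generally, an ideal ${\cal I}$ contained in some $N(u)$ defines a vertex, by choosing $t^+$ exactly for $t\in{\cal I}$.

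**Theorem 1.1** ([NR]; for the last assertion, [CMu], [Cp]). *The graph ${\cal X}$ is locally finite, and families of pairwise crossing walls have bounded size. If $W$ is affine-free, then its action on ${\cal X}$ is cocompact, so every vertex is at bounded distance from a chamber.*

Local finiteness gives a function $\lambda$ with the following property. If a wall $t$ separates two vertices lying within distance $k$ of a chamber $c$, then
$$d(c,tc)\le\lambda(k).\tag{1.2}$$
Indeed, after translating $c$ to $1$ there are only finitely many such walls.

The next lemma belongs to the theory of low elements (cf. [DFHM]). We include a short proof.

**Lemma 1.2.** *Let $\Sigma$ be a finite set of walls. Only finitely many $w\in W$ have all their descent walls in $\Sigma$.*

Proof. Let $h_s(w)$ be the half-space containing $w$ but not $ws$. If the lemma fails, there is an infinite set $Y\subseteq W$ on which $D(w)$ is a constant set $J$, and on which $h_s$ is constant for every $s\in J$. Shrink $Y$, keeping it infinite, so that the set $J'\supseteq J$ of those $s$ for which $h_s$ is constant on $Y$ is as large as possible.

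Fix $w_*\in Y$ and take any other $w\in Y$. A minimal gallery from $w$ to $w_*$ starts with some letter $s$, and $w_*\notin h_s(w)$. Hence $s\notin J'$. In particular $s\notin D(w)$, so $1\in h_s(w)$. The wall bounding $h_s(w)$ therefore lies in the finite set $N(w_*)$. It follows that infinitely many $w\in Y$ share the same $s\notin J'$ and the same $h_s(w)$. This contradicts the choice of $Y$. ◇

## 2. The residue of descents

From now on, until §8, $W$ is affine-free.

Let $u\in W$ and $J=D(u)$, and consider the residue $R=u^\circ W_J$. Its stabilizer $P=u^\circ W_J(u^\circ)^{-1}$ is a finite Coxeter group with generators $t_s=u^\circ s(u^\circ)^{-1}$, $s\in J$. These generators are the descent walls of $u$.

The reflections in $P$ are the *walls of $R$*. Their supports are taken with respect to the generators $t_s$ and regarded as subsets of $J$. These walls cross pairwise. They cut $W$ into *sectors*, each containing one chamber of $R$, and $P$ permutes the sectors simply transitively.

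The set $N(u)$ is the disjoint union of $N(u^\circ)$ and the set of walls of $R$. Every wall $t$ of $R$ is maximal in $N(u)$. Indeed, it is incomparable with the other walls of $R$, and $t\le t'\in N(u^\circ)$ would give $t\in N(u^\circ)$.

**Proposition 2.1.** *Let ${\cal I}\subseteq N(u)$ be an ideal. Suppose that every $s\in J$ lies in the support of some wall of $R$ belonging to ${\cal I}$. Then $\#(N(u)\setminus{\cal I})\le C$.*

Proof. Let $m$ be the vertex defined by the ideal ${\cal I}_0={\cal I}\cap N(u^\circ)$. It is enough to bound the distance from $u$ to $m$.

*Step 1. There is a chamber $c$ in the sector of $u^\circ$ at bounded distance from $m$.*

Theorem 1.1 provides a chamber $c_0$ at bounded distance from $m$. Let $t_1,\dots,t_k$ be the walls of $R$ that separate $c_0$ from $u^\circ$. They also separate $c_0$ from $m$, so each $d(c_0,t_ic_0)$ is bounded by (1.2). An element of a Coxeter group is the product, in a suitable order, of the walls that separate it from $1$. Applying this in $P$, we can order the $t_i$ so that $c=t_1\cdots t_kc_0$ lies in the sector of $u^\circ$. Then $d(c_0,c)\le\sum_i d(c_0,t_ic_0)\le C$.

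*Step 2. For every $s\in J$ the distance $d(c,t_sc)$ is bounded.*

Choose a wall $t\in{\cal I}$ of $R$ whose support contains $s$. The walls strictly below $t$ lie in ${\cal I}_0$, so ${\cal I}_0\cup\{t\}$ is an ideal. The corresponding vertex is adjacent to $m$ and is separated from it by $t$. By (1.2), $d(c,tc)\le C$.

Now let $g\in P$, and let $t'\in P$ be a reflection such that $t'g$ is longer than $g$ in $P$. Then $c$ and $gc$ are on the same side of $t'$, so $d(c,gc)<d(c,t'gc)$ by (1.1). Thus $g\mapsto d(c,gc)$ is increasing for the Bruhat order of $P$. Since $t_s$ precedes $t$ in that order, $d(c,t_sc)\le d(c,tc)\le C$.

*Step 3. The element $w=c^{-1}u$ has bounded length.*

Let $s\in D(w)$. The wall $t=usu^{-1}$ separates $u$ from $c$, and $|wsw^{-1}|=d(c,tc)$. If $s\in J$, this number is bounded by Step 2. If $s\notin J$, then $t\notin N(u)$, so $u$ and $m$ are on the same side of $t$. Hence $t$ separates $c$ from $m$, and $d(c,tc)$ is bounded by (1.2).

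So all descent walls of $w$ lie in a fixed finite set, and Lemma 1.2 bounds $|w|$. Together with Step 1, this bounds the distance from $u$ to $m$. ◇

**Corollary 2.2.** *Let $a\in W$ and $g=a^{-1}u^\circ$. If $g_J$ has support $J$, then $|g|\le|a|-|u|+C$.*

Proof. The chamber of $R$ nearest to $a$ is $u^\circ g_J^{-1}$. So the walls of $R$ in $N(a)$ are the walls $u^\circ t(u^\circ)^{-1}$ with $t\in N(g_J^{-1})$. Since $g_J^{-1}$ is a product of these $t$, their supports cover $J$. Proposition 2.1, applied to ${\cal I}=N(a)\cap N(u)$, gives $\#(N(u)\setminus N(a))\le C$. Therefore
$$|g|=d(a,u^\circ)=|a|-|u^\circ|+2\,\#(N(u^\circ)\setminus N(a))\le|a|-|u|+C.\qquad ◇$$

## 3. Counting prefixes

**Proposition 3.1.** *For $y\in W$ and $n,r\ge0$, the number of $u\preceq y$ with $r(u)=r$ and $|y|-|u|\le n$ is at most $C(n+1)^r$.*

Proof. For $t\in N(y)$ let ${\rm ht}(t)$ be the number of walls of $N(y)$ strictly above $t$. Walls of equal height are incomparable, so they cross. By Theorem 1.1, at most $C(n+1)$ walls have height $\le n$.

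Let $u$ be as in the statement. A finite irreducible Coxeter group contains a reflection of full support. So we can choose walls $t_1,\dots,t_r$ of the residue $u^\circ W_{D(u)}$ whose supports are the $r$ components of $D(u)$. These walls are maximal in $N(u)$, and hence ${\rm ht}(t_i)\le|y|-|u|\le n$.

By Proposition 2.1, $u$ is at bounded distance from the vertex defined by the ideal that $t_1,\dots,t_r$ generate. So each $r$-tuple of walls arises from boundedly many $u$. Since $r\le\#S$, the claim follows. ◇

For a complex number $z$ with $|z|<1$ we put
$$\epsilon=|1-z|,\qquad \kappa=\frac{|1-z|}{1-|z|}\ge1.$$

**Corollary 3.2.** *For every $y\in W$,*
$$\sum_{u\preceq y}\epsilon^{r(u)}|z|^{2(|y|-|u|)}\le C\kappa^{\#S}.\tag{3.1}$$

Proof. We have $|z|^{2k}\le|z|^k=(1-|z|)\sum_{n\ge k}|z|^n$. By Proposition 3.1, the terms with $r(u)=r$ contribute at most
$$C\epsilon^r(1-|z|)\sum_{n\ge0}(n+1)^r|z|^n\le C\,r!\,\kappa^r.\qquad ◇$$

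# II. The Hecke algebra

## 4. Products and multipliers

Fix $q_s>0$, with $q_s=q_{s'}$ whenever $s$ and $s'$ are conjugate, and put $p_s=q_s^{1/2}-q_s^{-1/2}$. The Hecke algebra ${\cal H}$ has a basis $(T_w)_{w\in W}$, with multiplication determined by
$$T_wT_s=\begin{cases}T_{ws}& s\notin D(w),\\ T_{ws}+p_sT_w& s\in D(w).\end{cases}\tag{4.1}$$
It has an involution $T_w^*=T_{w^{-1}}$ and a trace $\tau(T_w)=\delta_{w,1}$. The $T_w$ are orthonormal for $\langle\xi,\eta\rangle=\tau(\eta^*\xi)$.

The algebra ${\cal H}$ acts on $\ell^2(W)$ by left multiplication. Its norm closure is the reduced Hecke C\*-algebra, and its weak closure is ${\cal N}_q(W)$ (see [Dav, Ch. 19]). The CBAP asks for finite rank maps, of uniformly bounded cb norm, converging pointwise in norm to the identity. For the W\*CBAP the maps are normal and the convergence is pointwise ultraweak.

Write $T_xT_y=\sum_wf(x,y,w)T_w$. The *support* of an element of ${\cal H}$ is the set of $w$ at which its coefficient is non-zero. The span of $\{T_w\mid w\in W_J\}$ is denoted ${\cal H}_J$.

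**Lemma 4.1.** *If $f(x,y,w)\ne0$, then $|xy|\le|w|$ and $|yw^{-1}|\le|x|$. Moreover $|f(x,y,w)|\le M^{|w|}$, where $M=1+\max_s|p_s|$.*

Proof. The first inequality is proved by induction on $|y|$. Let $y=s\cdot y'$. Then $T_xT_y$ equals $T_{xs}T_{y'}$, plus the term $p_sT_xT_{y'}$ if $s\in D(x)$. In the latter case $x^{-1}$ and $y$ are on the same side of the wall $s$, so $|xy|<|xy'|$ by (1.1). The inductive hypothesis applies to both terms.

Next, $f(x,y,w)=\tau(T_xT_yT_{w^{-1}})=f(y,w^{-1},x^{-1})$. This gives the second inequality. It also shows that $f(x,y,w)$ is a coefficient of $T_yT_{w^{-1}}$, whose $\ell^2$-norm is at most $M^{|w|}$ by (4.1). ◇

A *multiplier* is a linear map $\Phi\colon{\cal H}\to{\cal H}$ of the form $\Phi(T_w)=\psi(|w|)T_w$. It satisfies $\tau(\Phi(a)b)=\tau(a\Phi(b))$. We write $\Phi_z$ for the multiplier with $\psi(n)=z^n$.

**Lemma 4.2.** *Let $\Phi$ be a multiplier, and let $A_j,B_j\colon{\cal H}\to{\cal H}$ be linear maps. Suppose that for all $\xi,\eta\in{\cal H}$*
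$$\Phi(\xi\eta)=\sum_j(A_j\xi)(B_j\eta),\qquad \sum_j\|A_j\xi\|_2^2\le\alpha^2\|\xi\|_2^2,\qquad\sum_j\|B_j\eta\|_2^2\le\beta^2\|\eta\|_2^2,$$
*the first sum being finite. Then $\|\Phi\|_{cb}\le\alpha\beta$.*

Proof. Put $A\xi=(A_j\xi)_j$ and $B\eta=((B_j(\eta^*))^*)_j$. These are linear maps into a direct sum of copies of $\ell^2(W)$, of norm at most $\alpha$ and $\beta$. For $a\in{\cal H}$,
$$\langle\Phi(a)\xi,\eta^*\rangle=\tau(a\,\Phi(\xi\eta))=\sum_j\langle aA_j\xi,(B_j\eta)^*\rangle.$$
Hence $\Phi(a)=B^*(a\otimes1)A$. ◇

## 5. Expansion of the radial multiplier

We begin with Möbius inversion for the prefix order.

**Lemma 5.1.** *For every function $F\colon W\to{\cal H}$ and every $y\in W$,*
$$F(y)=\sum_{y=u\cdot y'}\Big(\sum_{I\subseteq D(u)}(-1)^{\#I}z^{|w_I|}F(uw_I)T_{w_I}\Big)z^{|y'|}T_{y'}.\tag{5.1}$$

Proof. Put $u_1=uw_I$ and $y_1=w_I\cdot y'$. The right hand side becomes
$$\sum_{y=u_1\cdot y_1}F(u_1)z^{|y_1|}T_{y_1}\sum_{I\subseteq D(y_1^{-1})}(-1)^{\#I}.$$
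The inner sum vanishes unless $y_1=1$. ◇

We shall apply this to $\Phi_z(T_xT_y)$, first in $y$ and then in $x$. Define
$$\Delta_1(x,u)=\sum_{I\subseteq D(u)}(-1)^{\#I}z^{|w_I|}\,\Phi_z(T_xT_{uw_I})\,T_{w_I},$$
$$\Delta(v,u)=\sum_{I\subseteq D(v^{-1})}(-1)^{\#I}z^{|w_I|}\,T_{w_I}\,\Delta_1(w_Iv,u).$$
Lemma 5.1 and its mirror image give
$$\Phi_z(T_xT_y)=\sum_{x=x'\cdot v}\ \sum_{y=u\cdot y'}z^{|x'|+|y'|}\,T_{x'}\,\Delta(v,u)\,T_{y'}.\tag{5.2}$$

We want to show that $\Delta(v,u)$ is both local and small. The computation takes place in a finite Hecke algebra. For $W_J$ finite and $g\in W$, put
$$\Theta_J(g)=\sum_{I\subseteq J}(-1)^{\#I}z^{|w_I|}\,\Phi_z(T_gT_{w_Jw_I})\,T_{w_I}.$$
Since $\Phi_z(T_{g^J}b)=z^{|g^J|}T_{g^J}\Phi_z(b)$ for $b\in{\cal H}_J$, we have
$$\Theta_J(g)=z^{|g^J|}\,T_{g^J}\,\Theta_J(g_J),\qquad\Theta_J(g_J)\in{\cal H}_J.\tag{5.3}$$

**Lemma 5.2.** *Let $g\in W_J$, and let $J$ have $r$ irreducible components.*

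*a) The coefficients of $\Theta_J(g)$ have modulus at most $C\epsilon^r$.*

*b) $\Theta_J(g)=0$ unless the support of $g$ is $J$.*

Proof. a) The element $\Theta_J(g)$ is the product of the corresponding elements for the components of $J$. Each factor is a polynomial in $z$. It vanishes at $z=1$, where all its terms agree up to the sign $(-1)^{\#I}$. There are only finitely many pairs $(J,g)$.

b) Suppose that $g\in W_K$, where $K=J\setminus\{s\}$. Write $w_Jw_I=k_I\cdot l_I$, with $k_I\in W_K$ and $l_I$ shortest in $W_Kl_I$.

The set $N(w_Jw_I)$ consists of the reflections of $W_J$ outside $W_{I^*}$, where $I^*=w_JIw_J$. Also $N(k_I)=N(w_Jw_I)\cap W_K$. So $k_I$ depends only on $I^*\cap K$. In particular, it does not change when $w_Jsw_J$ is added to $I$ or removed from $I$.

We have $w_J=k_I\cdot l_I\cdot w_I$ and $T_gT_{k_I}\in{\cal H}_K$. Hence
$$z^{|w_I|}\Phi_z(T_gT_{w_Jw_I})T_{w_I}=\Phi_z(T_gT_{k_I})\,z^{|k_I^{-1}w_J|}\,T_{k_I^{-1}w_J}.$$
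The right hand side depends only on $k_I$. Thus the terms of $\Theta_J(g)$ cancel in pairs. ◇

**Proposition 5.3.** *If $\Delta(v,u)\neq0$, then $|vu|\le C$. The support of $\Delta(v,u)$ lies in the ball of radius $C$, and its coefficients have modulus at most $C\epsilon^{(r(u)+r(v^{-1}))/2}$.*

Proof. Let $J=D(u)$. Since $uw_I=u^\circ\cdot(w_Jw_I)$ for $I\subseteq J$, we have
$$\Delta_1(x,u)=\sum_gf(x,u^\circ,g)\,\Theta_J(g).\tag{5.4}$$

Consider a non-zero term. By (5.3) and Lemma 5.2 b), $g_J$ has support $J$. Put $a=u^\circ g^{-1}$. Lemma 4.1 gives $|a|\le|x|$ and $|xu^\circ|\le|g|$. By Corollary 2.2,
$$|xu^\circ|\le|g|\le|x|-|u|+C.$$
The term in question is supported on $gW_J$. Hence $\Delta_1(x,u)$ is supported on elements of length at most $|x|-|u|+C$, and it vanishes unless $|xu|\le|x|-|u|+C$.

In passing from $\Delta_1$ to $\Delta$, all lengths change by bounded amounts. So for every $h$ in the support of $\Delta(v,u)$,
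$$|h|\le|v|-|u|+C,\qquad|vu|\le|v|-|u|+C.\tag{5.5}$$
The linear anti-automorphism $T_w\mapsto T_{w^{-1}}$ commutes with $\Phi_z$, and it takes $\Delta(v,u)$ to $\Delta(u^{-1},v^{-1})$. Therefore (5.5) also holds with $|u|-|v|$ in place of $|v|-|u|$. Adding the two versions, we find that $|h|$ and $|vu|$ are bounded.

Since $|h|$ is bounded, only terms of (5.4) with $|g|$ bounded contribute to the coefficient of $\Delta(v,u)$ at $h$. There are boundedly many of them, and their factors $f(x,u^\circ,g)$ are bounded by Lemma 4.1. By (5.3) and Lemma 5.2 a), the coefficient has modulus at most $C\epsilon^{r(u)}$. By symmetry it also has modulus at most $C\epsilon^{r(v^{-1})}$. Take the geometric mean of the two bounds. ◇

## 6. Norm estimate

**Theorem 6.1.** *For $|z|<1$ we have $\|\Phi_z\|_{cb}\le C\kappa^{\#S}$.*

Proof. Let $j=(v,u,h)$ run over the triples for which the coefficient $\gamma_j$ of $\Delta(v,u)$ at $h$ is non-zero. By Proposition 5.3, each $v$ and each $u$ occurs in boundedly many triples. Define
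$$A_jT_x=\epsilon^{r(v^{-1})/2}z^{|x'|}T_{x'}\quad\hbox{if }x=x'\cdot v,$$
$$B_jT_y=\epsilon^{-r(v^{-1})/2}\gamma_j\,z^{|y'|}T_hT_{y'}\quad\hbox{if }y=u\cdot y',$$
and let these maps vanish on the other basis vectors. Formula (5.2) says that $\Phi_z(\xi\eta)=\sum_j(A_j\xi)(B_j\eta)$.

The operator norms of the $T_h$ involved are bounded, and $\epsilon^{-r(v^{-1})/2}|\gamma_j|\le C\epsilon^{r(u)/2}$. For $\eta=\sum_y\eta_yT_y$, estimate (3.1) gives
$$\sum_j\|B_j\eta\|_2^2\le C\sum_y|\eta_y|^2\sum_{u\preceq y}\epsilon^{r(u)}|z|^{2(|y|-|u|)}\le C\kappa^{\#S}\|\eta\|_2^2.$$
The same estimate holds for the $A_j$, by (3.1) applied to $x^{-1}$. Lemma 4.2 completes the proof. ◇

The passage to finite supports is standard. We state it so that it can be used again in Part III.

**Lemma 6.2.** *Let $\|\cdot\|$ be a supremum of seminorms on functions $\psi\colon{\bf N}\to{\bf C}$, each depending on finitely many values of $\psi$. Suppose that $\psi_z(n)=z^n$ satisfies $\|\psi_z\|\le C\kappa^{\#S}$ for all $|z|<1$. Then there are finitely supported $\psi_i\colon{\bf N}\to[0,1]$ that converge to $1$ pointwise and satisfy $\|\psi_i\|\le C+1$.*

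Proof. Cauchy's formula on the circle $|z|=1-1/(n+2)$ shows that the indicator function of $\{n\}$ has norm $O((n+2)^{\#S})$. So for $0<z<1$ the truncations of $\psi_z$ converge to $\psi_z$ in norm. For such $z$ we have $\kappa=1$. Let $z\to1$, and truncate each $\psi_z$ far enough out. ◇

**Proof of Theorem 0.3.** Apply Lemma 6.2 to the cb norm of multipliers on ${\cal H}$. The resulting maps
$$a\mapsto\sum_w\psi_i(|w|)\,\tau(T_w^*a)\,T_w$$
are normal and have finite rank. By Kaplansky's density theorem, their cb norms on ${\cal N}_q(W)$ are the same as on ${\cal H}$.

They converge to the identity pointwise in norm on ${\cal H}$, and hence on its norm closure. On ${\cal N}_q(W)$ they converge pointwise in the 2-norm. Being uniformly bounded, they converge pointwise ultraweakly. ◇

# III. Buildings

## 7. The gallery kernel

The *Schur norm* of a kernel $k$ is the infimum of $\sup_a\|\xi_a\|\sup_b\|\eta_b\|$ over all Hilbert space factorizations $k(a,b)=\langle\eta_b,\xi_a\rangle$. It equals the supremum of the Schur norms of the finite submatrices of $k$ (see [BO, App. D]).

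A group $G$ is weakly amenable if there are $\varphi_i\in C_c(G)$ that converge to $1$ uniformly on compact sets, such that the kernels $\varphi_i(g^{-1}h)$ have uniformly bounded Schur norms.

Let $X$ be the set of chambers of a building of affine-free type $(W,S)$, with panels of bounded size. Let $\delta$ be its Weyl distance, and let $d=|\delta|$ be its gallery distance.

**Theorem 7.1.** *For $|z|<1$, the kernel $z^{d(a,b)}$ on $X$ has Schur norm at most $C\kappa^{\#S}$.*

Proof. Fix a chamber $o$. For $b\in X$ and a prefix $u$ of $\delta(o,b)$, there is a unique chamber $b[u]$ on a minimal gallery from $o$ to $b$ with $\delta(o,b[u])=u$. We write $e\preceq b$ if $e=b[u]$ for some $u$. If $\delta(o,e)=u$, we put
$$|e|=|u|,\quad D(e)=D(u),\quad r(e)=r(u),\quad e_I=e[uw_I]\ \ (I\subseteq D(e)).$$
Define
$$\Delta_1(a,e)=\sum_{I\subseteq D(e)}(-1)^{\#I}z^{|w_I|+d(a,e_I)},\qquad \Delta(c,e)=\sum_{I\subseteq D(c)}(-1)^{\#I}z^{|w_I|}\Delta_1(c_I,e).$$
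The kernel $\Delta$ is symmetric. The regrouping used in Lemma 5.1, applied in each variable, gives
$$z^{d(a,b)}=\sum_{c\preceq a}\sum_{e\preceq b}z^{d(c,a)}\,\Delta(c,e)\,z^{d(e,b)}.\tag{7.1}$$

We now estimate $\Delta_1(a,e)$. Let $u=\delta(o,e)$ and $J=D(e)$, and let $R$ be the $J$-residue of $e$. Put $e^\circ=e_J$ and $g=\delta(a,e^\circ)$. Let $a'$ be the projection of $a$ to $R$, so that $\delta(a',e^\circ)=g_J$. By the gate property,
$$\Delta_1(a,e)=z^{d(a,a')}\sum_{I\subseteq J}(-1)^{\#I}z^{|w_I|+d(a',e_I)}.\tag{7.2}$$
The residue $R$ is a product of buildings, one for each component of $J$. Accordingly, the sum in (7.2) is a product of $r(e)$ polynomials. Each of them vanishes at $z=1$ and has bounded degree and bounded coefficients. Hence
$$|\Delta_1(a,e)|\le C\epsilon^{r(e)}.\tag{7.3}$$

Suppose that $g_J\in W_K$, where $K=J\setminus\{s\}$. Then $a'$ lies in the $K$-residue of $e^\circ$. In the notation of Lemma 5.2 b), the projection of $e_I$ to that residue is $e[u^\circ k_I]$. Therefore
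$$|w_I|+d(a',e_I)=|w_J|-|k_I|+d(a',e[u^\circ k_I]).$$
This depends only on $k_I$, so the terms of (7.2) cancel in pairs, as before.

Thus $\Delta_1(a,e)\ne0$ forces $g_J$ to have support $J$. Take an apartment containing $o$ and $e$, and identify it with $W$ so that $o=1$. Retract $X$ onto it with center $e^\circ$. The image $\bar a$ of $a$ satisfies $\bar a^{-1}u^\circ=g$. It also satisfies $|\bar a|\le|a|$, because the retraction fixes $o$ and does not increase distances. Corollary 2.2 gives $d(a,e^\circ)=|g|\le|a|-|e|+C$.

It follows that $\Delta(c,e)\ne0$ implies $d(c,e)\le|c|-|e|+C$. Adding the symmetric inequality, we get $d(c,e)\le C$. By (7.3) and symmetry, the matrix
$$\widetilde\Delta(c,e)=\epsilon^{-(r(c)+r(e))/2}\Delta(c,e)$$
has bounded entries. It has boundedly many non-zero entries in each row and column, so its norm on $\ell^2(X)$ is bounded.

Let $\xi_b(e)=\epsilon^{r(e)/2}z^{d(e,b)}$ for $e\preceq b$, and let $\xi_b(e)=0$ otherwise. By (7.1), $z^{d(a,b)}=\langle\widetilde\Delta\xi_b,\overline{\xi_a}\rangle$. By (3.1), $\|\xi_b\|^2\le C\kappa^{\#S}$. ◇

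**Proof of Theorem 0.1 a).** Apply Lemma 6.2 to the Schur norm of the kernel $\psi(d(a,b))$, and put $\varphi_i(g)=\psi_i(d(o,go))$. These functions are locally constant and compactly supported, and they converge to $1$ uniformly on compact sets. Moreover $\varphi_i(g^{-1}h)=\psi_i(d(go,ho))$, so the Schur norms are uniformly bounded. ◇

## 8. Affine residues

We now drop the assumption that $W$ is affine-free. The converse direction rests on two known results.

1. A thick, locally finite, irreducible Euclidean building of dimension at least 2 with a strongly transitive automorphism group is the Bruhat–Tits building of a simple algebraic group over a non-archimedean local field ([CC], [CMo]).
2. If ${\bf G}$ is almost simple of rank at least 2 over such a field $F$, then ${\bf G}(F)$ is not weakly amenable ([LS], [Li]).

**Proof of Theorem 0.1 b).** Let $(\varphi_i)$ witness the weak amenability of $G$, and let $B$ be the stabilizer of a chamber $o$. Averaging over $B\times B$ does not increase Schur norms, so we may assume that the $\varphi_i$ are $B$-bi-invariant.

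By Weyl-transitivity, $\varphi_i(g)=\theta_i(\delta(o,go))$ for finitely supported functions $\theta_i$ on $W$ that converge to $1$ pointwise. The kernels $\theta_i(\delta(a,b))$ on $X$ have uniformly bounded Schur norms.

Suppose that $X$ has a residue $R$ of irreducible affine type and rank at least 3. The restrictions of these kernels to $R$ are invariant under all type-preserving automorphisms of $R$. As in the proof of a), it follows that every locally compact group acting on $R$ by such automorphisms, with compact open stabilizers, is weakly amenable.

The stabilizer of $R$ in $G$ is Weyl-transitive on $R$. Every finite subset of a Euclidean apartment lies in the convex hull of two chambers of that apartment. By local finiteness, the full type-preserving automorphism group of $R$ is therefore strongly transitive.

By 1, $R$ is the building of a group ${\bf G}(F)$ of rank at least 2, which we may take to be simply connected. This group acts on $R$ preserving types and with compact open stabilizers. So it is weakly amenable, contrary to 2. ◇

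**Proof of Corollary 0.2.** Let $X_+$ and $X_-$ be the twin buildings of $\Lambda$, and let ${\bf F}$ be the field. Theorem 0.1 applies directly to the action of $\overline\Lambda$ on $X_+$.

The group $\Lambda$ acts with finite stabilizers on $X_+\times X_-$, a building of type $W\times W$. If $W$ is affine-free, then so is $W\times W$, and $\Lambda$ is weakly amenable.

Suppose instead that $J\subseteq S$ is irreducible affine of rank at least 3. The Levi subgroup $\Lambda_J$ acts Weyl-transitively on each of two twinned $J$-residues, and with finite kernel on their product. Since $W_J$ has polynomial growth, the series $\sum_{w\in W_J}(\#{\bf F})^{-|w|}$ converges. By [Re], the image of $\Lambda_J$ is then a lattice in the product of its closures in the automorphism groups of the two residues.

These closures are not weakly amenable, by Theorem 0.1 b). Weak amenability passes to closed subgroups, to quotients by finite normal subgroups, and from a lattice to the ambient group ([CH], [Ha2]). Hence $\Lambda$ is not weakly amenable. ◇

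## References

[AB] P. Abramenko and K. Brown, *Buildings: theory and applications*, Grad. Texts in Math. 248, Springer, 2008.

[BD] U. Bader and J. Dymara, *Boundary unitary representations—right-angled hyperbolic buildings*, J. Mod. Dyn. **10** (2016), 413–437.

[BB] A. Björner and F. Brenti, *Combinatorics of Coxeter groups*, Grad. Texts in Math. 231, Springer, 2005.

[BCW] M. Borst, M. Caspers and M. Wasilewski, *Bimodule coefficients, Riesz transforms on Coxeter groups and strong solidity*, arXiv:2109.00588.

[BO] N. Brown and N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

[Cp] P.-E. Caprace, *Conjugacy of 2-spherical subgroups of Coxeter groups and parallel walls*, Algebr. Geom. Topol. **6** (2006), 1987–2029.

[CC] P.-E. Caprace and C. Ciobotaru, *Gelfand pairs and strong transitivity for Euclidean buildings*, Ergodic Theory Dynam. Systems **35** (2015), 1056–1078.

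[CMo] P.-E. Caprace and N. Monod, *An indiscrete Bieberbach theorem: from amenable CAT(0) groups to Tits buildings*, J. Éc. polytech. Math. **2** (2015), 333–383.

[CMu] P.-E. Caprace and B. Mühlherr, *Reflection triangles in Coxeter groups and biautomaticity*, J. Group Theory **8** (2005), 467–489.

[Ca] M. Caspers, *Absence of Cartan subalgebras for right-angled Hecke von Neumann algebras*, Anal. PDE **13** (2020), 1–28.

[CH] M. Cowling and U. Haagerup, *Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one*, Invent. Math. **96** (1989), 507–549.

[Dav] M. Davis, *The geometry and topology of Coxeter groups*, Princeton University Press, 2008.

[DFHM] M. Dyer, S. Fishel, C. Hohlweg and A. Mark, *Shi arrangements and low elements in Coxeter groups*, Proc. Lond. Math. Soc. **129** (2024).

[DJ] J. Dymara and T. Januszkiewicz, *Cohomology of buildings and their automorphism groups*, Invent. Math. **150** (2002), 579–627.

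[Fe] G. Fendler, *Weak amenability of Coxeter groups*, preprint, 2002.

[GH] E. Guentner and N. Higson, *Weak amenability of CAT(0)-cubical groups*, Geom. Dedicata **148** (2010), 137–156.

[Ha1] U. Haagerup, *An example of a non nuclear C\*-algebra, which has the metric approximation property*, Invent. Math. **50** (1979), 279–293.

[Ha2] U. Haagerup, *Group C\*-algebras without the completely bounded approximation property*, J. Lie Theory **26** (2016), 861–887.

[Ja] T. Januszkiewicz, *For Coxeter groups $z^{|g|}$ is a coefficient of a uniformly bounded representation*, Fund. Math. **174** (2002), 79–86.

[LS] V. Lafforgue and M. de la Salle, *Noncommutative $L^p$-spaces without the completely bounded approximation property*, Duke Math. J. **160** (2011), 71–116.

[Li] B. Liao, *Approximation properties for p-adic symplectic groups and lattices*, preprint, 2015.

[Mi] N. Mizuta, *A Bożejko–Picardello type inequality for finite-dimensional CAT(0) cube complexes*, J. Funct. Anal. **254** (2008), 760–772.

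[NR] G. Niblo and L. Reeves, *Coxeter groups act on CAT(0) cube complexes*, J. Group Theory **6** (2003), 399–413.

[Oz] N. Ozawa, *Weak amenability of hyperbolic groups*, Groups Geom. Dyn. **2** (2008), 271–280.

[PS] T. Pytlik and R. Szwarc, *An analytic family of uniformly bounded representations of free groups*, Acta Math. **157** (1986), 287–309.

[Re] B. Rémy, *Construction de réseaux en théorie de Kac–Moody*, C. R. Acad. Sci. Paris Sér. I Math. **329** (1999), 475–478.

[RX] É. Ricard and Q. Xu, *Khintchine type inequalities for reduced free products and applications*, J. Reine Angew. Math. **599** (2006), 27–59.
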